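\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\p}{\partial}

\begin{document}

\title[Minimizing movements and triple junctions]{Consistency of minimizing movements with smooth mean curvature flow of partitions with triple junctions}
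\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{minimizing movements, partitions, triple junctions, mean curvature flow, paired calibrations, error estimate}


\begin{abstract}
We prove that the minimizing movement scheme for partitions of $\R^n$, $n\ge2$, converges to the smooth mean curvature flow with triple junctions for as long as this flow exists. The number of phases is arbitrary, and convergence of the energies is not assumed. For a small time step $\tau$, every step of the scheme has exactly one minimizer. This minimizer is a regular partition at Hausdorff distance $O(\tau)$ from the smooth flow, and the order is optimal.
\end{abstract}

\maketitle

\section{Introduction}

The scheme of Almgren, Taylor and Wang \cite{ATW} and of Luckhaus and Sturzenhecker \cite{LS} produces a weak mean curvature flow by repeatedly minimizing the perimeter plus a distance term. The first test of such a construction is consistency: does it return the classical flow when there is one? For a single set the answer is yes \cite{ATW}. For droplets with a prescribed contact angle, whose minimizing movements were constructed in \cite{BKd}, consistency in $\R^3$ is due to Kholmatov \cite{Kh}; see \cite{EJ} for a related scheme in bounded domains. The proofs in \cite{ATW,Kh} trap the discrete flow between barriers, and so depend on a comparison principle. For the volume-preserving flow of a single set, Julin and Niinikoski \cite{JN} use a uniform ball condition instead.

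A droplet with contact angle $\pi/3$, reflected across the substrate, is a symmetric lens: three interfaces meeting along a triple junction. The general problem behind it is the motion of a partition, the standard model of grain growth. There, neither a comparison principle nor a ball condition is available. Minimizing movements of partitions were proposed by De Giorgi \cite{DG} and constructed in \cite{Ca,BKp,BCK}. The consistency results of \cite{BKp} concern bounded phases at positive distance from one another, so that no junction is present. To our knowledge, consistency in the presence of triple junctions has not been established in the literature, even for planar networks. We prove it here in every dimension, with the optimal rate.

We begin with the definitions. A \emph{partition} is a family $E=(E_1,\dots,E_N)$ of essentially disjoint sets of finite perimeter which cover $\R^n$, with $|E_i|<\infty$ for $i<N$. On $\p^*E_i\cap\p^*E_j$ we write $\nu_{ij}$ for the outer normal of $E_i$. Given surface tensions $\sigma_{ij}=\sigma_{ji}>0$ and weights $m_i>0$, set
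$$
\cP(E):=\sum_{i<j}\sigma_{ij}\,\cH^{n-1}(\p^*E_i\cap\p^*E_j)
$$
and
\begin{equation}\label{functional}
\cF(E;F,\tau):=\cP(E)+\frac1\tau\sum_{i=1}^N m_i\int_{E_i\Delta F_i}\dist(x,\p^*F_i)\,dx .
\end{equation}
With equal tensions and equal weights this is the functional of \cite{BKp}, up to normalization. As in \cite{FHLS}, we assume throughout that
\begin{equation}\label{simplex}
\sigma_{ij}=|q_i-q_j|\quad\text{for some affinely independent } q_1,\dots,q_N\in\R^{N-1}.
\end{equation}
This holds for equal tensions, and for $N=3$ it amounts to the strict triangle inequalities. For $N\ge4$ the triangle inequalities alone are not enough (Remark \ref{rem:sharp}).

\begin{definition}[\textbf{Flat flow and GMM}]
A (discrete) \emph{flat flow} starting from $E^0$ is a sequence of partitions such that $E(\tau,0)=E^0$ and $E(\tau,k)$ minimizes $\cF(\cdot\,;E(\tau,k-1),\tau)$ among all partitions. A family $\{F(t)\}$ is a \emph{generalized minimizing movement} (GMM) starting from $E^0$ if there are $\tau_l\to0^+$ and flat flows with $|E_i(\tau_l,\lfloor t/\tau_l\rfloor)\Delta F_i(t)|\to0$ for all $i$ and $t$.
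\end{definition}

\begin{definition}[\textbf{Smooth flow}]\label{def:smooth}
(a) A partition into nonempty open sets is \emph{regular} if every interface $\Gamma_{ij}(E):=\p E_i\cap\p E_j$ is a (possibly empty) compact $C^2$-hypersurface with (possibly empty) boundary, and one of the following holds near each point of an interface. Either a single interface separates two phases, or three interfaces meet along their common boundary and separate three distinct phases, with angles in $(0,\pi)$. The points of the second kind form the \emph{junction} $\cJ(E)$.

(b) An $L^1$-continuous family $\{E(t)\}_{t\in[0,T^\dag)}$ of regular partitions is a \emph{smooth mean curvature flow} if there are diffeomorphisms $\Psi_t:\Gamma_{ij}(E(0))\to\Gamma_{ij}(E(t))$, smooth in $(x,t)$ up to the boundary and up to $t=0$, which agree on $\cJ(E(0))$, and if
\begin{align}
(m_i+m_j)V_{ij}&=-\sigma_{ij}H_{ij} &&\text{on }\Gamma_{ij},\label{mcf}\\
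\sigma_{ij}\nu_{ij}+\sigma_{jk}\nu_{jk}+\sigma_{ki}\nu_{ki}&=0 &&\text{where the phases $i,j,k$ meet.}\label{herring}
\end{align}
Here $V_{ij}$ is the velocity in the direction $\nu_{ij}$, and $H_{ij}=\Div\nu_{ij}$.
\end{definition}

Equation \eqref{herring} is Herring's angle condition. For the existence theory of classical flows with triple junctions we refer to \cite{BR,MNPS} in the plane and to \cite{DGK} in higher dimensions. Our main result is the following.

\begin{theorem}[\textbf{Consistency with triple junctions}]\label{teo:main}
Let $n,N\ge2$, assume \eqref{simplex}, and let $\{E(t)\}_{t\in[0,T^\dag)}$ be a smooth mean curvature flow. For every $T<T^\dag$ there are $\tau_0,C>0$ such that the following holds whenever $0<\tau<\tau_0$ and $k\tau\le T$.
\begin{itemize}
\item[\rm(a)] Up to step $k$ there is exactly one flat flow starting from $E(0)$. The partition $E(\tau,k)$ is regular, satisfies \eqref{herring}, and is the image of $E(k\tau)$ under a bi-Lipschitz homeomorphism of $\R^n$.
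\item[\rm(b)] For all phases and all nonempty interfaces,
\begin{gather*}
\dist_{\rm Hausdorff}\big(\Gamma_{ij}(E(\tau,k)),\Gamma_{ij}(E(k\tau))\big)\le C\tau,\\
|E_i(\tau,k)\Delta E_i(k\tau)|+|\cP(E(\tau,k))-\cP(E(k\tau))|\le C\tau .
\end{gather*}
\end{itemize}
In particular, every GMM starting from $E(0)$ coincides with $E(t)$ for all $t\in[0,T^\dag)$.
\end{theorem}

The order $\tau$ cannot be improved (Remark \ref{rem:sharp}). The theorem does not cover points where four or more phases meet, singular times, or flows that become smooth only for $t>0$.

Let us compare it with other results. The convergence theorems of \cite{LS} and, for multiphase thresholding, of \cite{LO} assume convergence of the energies, which here is a conclusion. De Gennaro and Stuvard \cite{DS} recently obtained a Brakke--BV structure for flat flows of sets without that assumption. Weak--strong uniqueness with junctions is known for planar networks \cite{FHLS} and for double bubbles in $\R^3$ \cite{HL}. Combining compactness with such a uniqueness theorem is a natural route to qualitative consistency in those two cases, but it yields no rate and no information on the discrete partitions. For particular Allen--Cahn systems, Fischer and Marveggio \cite{FM} prove a rate of convergence, and Laux and Takasao \cite{LT} prove convergence to a Brakke flow.

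Our proof does not use the regularity theory of minimizers. It has two parts.

First, we construct a classical solution of the Euler--Lagrange equations of the scheme, as a graph over the smooth flow. Within distance $O(\tau)$ of the junction, the distance term in \eqref{functional} does not approximate the normal velocity at all: the error is of order one. As a distribution, however, this error is a force of size $O(\tau)$ on the junction, and we control its effect in $W^{1,p}$. The parametrization is a variant of the one in \cite{DGK}, with the three sheets folded onto one collar as in \cite{KNS}.

Second, we show that each partition so constructed is the unique global minimizer of its step. We use a paired calibration in the sense of Lawlor and Morgan \cite{LM}, glued over wedges as in \cite{FHLS}. The resulting inequality may have the wrong sign in a thin tube around the junction. We absorb this defect by a trace inequality, \eqref{trace} below, which holds for arbitrary partitions of finite perimeter.

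Section \ref{sec:prelim} contains the parametrization, the linear estimates (Lemma \ref{lem:stability}), the expansion of the Euler--Lagrange equation (Lemma \ref{lem:expansion}) and the minimality criterion (Proposition \ref{prop:minimal}). Theorem \ref{teo:main} is proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation}
We fix the smooth flow, $T<T^\dag$, an exponent $p\ge4n$ with conjugate $p'$, and $\alpha:=1/10$. Positive constants $c,C$ may depend on these data, but never on $\tau$, which is always taken small. We put $t_k:=k\tau$. The signed distance $\sd_A$ from $\p A$ is negative in $A$, and the distance from the empty set is $+\infty$. The norms of $L^q$ and $W^{l,q}$ are $\|\cdot\|_q$ and $\|\cdot\|_{l,q}$.

\subsection{Partitions close to the smooth flow}
Let $M$ be the disjoint union of the interfaces $\Gamma_{ij}(E(0))$, $i<j$, with the metric and measure induced by $\R^n$. On $\Gamma_{ij}(E(0))$ put $\sigma:=\sigma_{ij}$ and $m:=m_i+m_j$, and let $\nu_t,H_t,V_t$ be the pullbacks of $\nu_{ij},H_{ij},V_{ij}$ by $\Psi_t$.

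Near $\p M$ we use collar coordinates $(y,r)$, where $y\in\cJ(E(0))$ and $r$ is the distance from $\p M$. There are three sheets over each component of the junction. We label them $a=1,2,3$ and orient them so that \eqref{herring} reads $\sum_a\sigma_a\nu_a=0$; reversing an orientation changes the sign of all normal components. \emph{In the collar, a function $u$ on $M$ is regarded as the vector $(u_1,u_2,u_3)(y,r)$.} Pointwise bounds, and expressions such as ``a smooth function of $(u,\nabla u)$'', refer to this vector.

We may assume that $\p_r\Psi_t$ is the inner unit conormal at $r=0$. Indeed, near $\p M$ one can parametrize each interface by the normal exponential map of its boundary. The velocity field of this parametrization and that of $\Psi_t$ have the same normal component and agree on the boundary, so it suffices to glue them with a cutoff and integrate. With this normalization the three metrics induced by $\Psi_t$ coincide at $r=0$, and so do the three values of the Jacobian $\Jac\Psi_t$.

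We call $u:M\to\R$ \emph{admissible} if $\sum_a\sigma_au_a=0$ at $r=0$, and denote by $\cV^q$ the space of admissible functions in $W^{1,q}(M)$. By \eqref{herring}, $u$ is admissible exactly when $u_a=w\cdot\nu_a$ at $r=0$ for a vector $w$ normal to the junction. The angles at the junction are determined by the tensions, so there are constants $\lambda_{ab}$ with $\p_r\Psi_{t,a}=\sum_b\lambda_{ab}\nu_{t,b}$ at $r=0$. Let $\chi(r)$ be a cutoff supported in the collar with $\chi(0)=1$, and set
$$
(W_tu)_a:=u_a\nu_{t,a}+\chi(r)\Big(\sum_b\lambda_{ab}u_b\Big)\p_r\Psi_{t,a},
$$
with $W_tu:=u\nu_t$ outside the collar. Then $W_tu\cdot\nu_t=u$. If $u$ is admissible, all three values of $W_tu$ at $r=0$ equal $w$.

If moreover $\|u\|_{C^1}$ is small, then $W_tu\circ\Psi_t^{-1}$ extends to a map of $\R^n$ with small Lipschitz constant, bounded by $C\|u\|_\infty$. Adding the identity gives a bi-Lipschitz homeomorphism, and we denote by $E[t,u]$ the image of $E(t)$. For $u\in C^2$ this is a regular partition, whose interfaces are parametrized by $\Psi_t+W_tu$.

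For $E=E[t,u]$ write $\varrho:=\dist(\cdot,\cJ(E))$, $\delta_{ij}:=\dist(\cdot,\Gamma_{ij}(E))$ and $d_i:=\dist(\cdot,E_i)$. There is $c_0\in(0,1/4)$, independent of $t$ and $u$, such that
\begin{equation}\label{separation}
\begin{aligned}
\delta_{ij}+\delta_{kl}&\ge4c_0\min\{\varrho,1\} &&\text{if }\{i,j\}\ne\{k,l\},\\
d_i&\ge c_0\min\{\delta_{ij},1\} &&\text{in }E_j,\ j\ne i.
\end{aligned}
\end{equation}
These inequalities hold for $E(t)$ by Definition \ref{def:smooth} and compactness, and they survive bi-Lipschitz maps.

\subsection{The linearized system}
Set
$$
\langle u,\varphi\rangle:=\int_M m\,u\varphi,\qquad a_t(u,\varphi):=\int_M\sigma\,(du,d\varphi)_t,
$$
where $(\cdot,\cdot)_t$ is the metric induced by $\Psi_t$. Let $\|\cdot\|_{-1,q}$ be the norm of $(\cV^{q'})^*$, in which functions are embedded through $\langle\cdot,\cdot\rangle$. Let $A_t:\cV^q\to(\cV^{q'})^*$ be the operator defined by $a_t$; it is Lipschitz in $t$. We use the standard interpolation inequalities
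\begin{equation}\label{interpolation}
\|\varphi\|_q^2\le C\|\varphi\|_{-1,q}\|\varphi\|_{1,q},\qquad
\|\varphi\|_\infty\le C\|\varphi\|_p^{3/4}\|\varphi\|_{1,p}^{1/4}.
\end{equation}
Integrating $\p_r|\varphi|^{p'}$ in the collar also gives
\begin{equation}\label{bracket}
\|\varphi\|_{p'}+\sup_r\int_{\cJ(E(0))}|\varphi(y,r)|\,dy\le C[\varphi],\qquad
[\varphi]:=\|\varphi\|_{p'}^{1/p}\,\|\varphi\|_{1,p'}^{1-1/p}.
\end{equation}

\begin{lemma}\label{lem:linear}
The following holds uniformly in $t\in[0,T]$.
\begin{itemize}
\item[\rm(a)] Let $q\in\{p,p'\}$ and $R:=(I+\tau A_t)^{-1}$. For $1\le l\le T/\tau$,
$$
\|R^l\psi\|_{1,q}\le Ct_l^{-1}\|\psi\|_{-1,q},\qquad \|R^l\psi\|_q\le Ct_l^{-1/2}\|\psi\|_{-1,q}.
$$
\item[\rm(b)] If $u\in\cV^p$ and $a_t(u,\varphi)=\int_M(f\varphi+G\cdot\nabla\varphi)$ for all $\varphi\in\cV^{p'}$, then
\begin{align*}
\|u\|_{2,p}&\le C(\|f\|_p+\|G\|_{1,p}+\|u\|_p),\\
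\|u\|_{C^{2,\alpha}}&\le C(\|f\|_{C^\alpha}+\|G\|_{C^{1,\alpha}}+\|u\|_p).
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
In the collar, $A_t$ is a system with principal part $-(\sigma_a/m_a)\Delta$ and boundary conditions
$$
\textstyle\sum_a\sigma_au_a=0,\qquad \p_ru_1=\p_ru_2=\p_ru_3 .
$$
After a constant change of unknowns, these are one Dirichlet and two conormal conditions for a symmetric, strongly elliptic system.

We check the Lopatinskii--Shapiro condition with parameter. Let $\xi$ be the tangential frequency, $\operatorname{Re}\lambda\ge0$ and $(\xi,\lambda)\ne0$. The decaying solutions of the frozen system are $z_ae^{-\omega_ar}$, with $\omega_a^2=|\xi|^2+\lambda m_a/\sigma_a$ and $\operatorname{Re}\omega_a>0$. The boundary conditions say that $\omega_az_a=:z$ does not depend on $a$ and that $z\sum_a\sigma_a/\omega_a=0$. The sum has positive real part, so $z=0$.

Hence the classical theory of elliptic systems, which works by localization, applies. It gives (b), see \cite{ADN}. It also shows that $-A_t$, with domain $\cV^q$, generates an analytic semigroup on $(\cV^{q'})^*$; see \cite[Sections 4--8]{Am}. Thus
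$$
\|e^{-sA_t}\psi\|_{-1,q}+s\|e^{-sA_t}\psi\|_{1,q}\le Ce^{Cs}\|\psi\|_{-1,q}.
$$
The formula $R^l=\frac1{(l-1)!}\int_0^\infty s^{l-1}e^{-s}e^{-\tau sA_t}ds$ for $l\ge2$, and the resolvent estimate for $l=1$, give
$$
\|R^l\psi\|_{-1,q}+t_l\|R^l\psi\|_{1,q}\le C\|\psi\|_{-1,q}.
$$
Now (a) follows from \eqref{interpolation}.
\end{proof}

\begin{lemma}[\textbf{Stability}]\label{lem:stability}
Let $t_k\le T$ and $u_0=0$. Suppose that $u_1,\dots,u_k\in\cV^p$ satisfy
$$
\frac{u_j-u_{j-1}}\tau+A_{t_j}u_j=\cR_j,\qquad |\cR_j(\varphi)|\le b_j\big([\varphi]+\sqrt\tau\|\varphi\|_{1,p'}\big)\quad\text{for all }\varphi\in\cV^{p'}.
$$
Then, with $\gamma:=1-\frac1{2p}$,
$$
\|u_k\|_{1,p}\le C\sum_{j=1}^k\tau\,t_{k-j+1}^{-\gamma}\,b_j+C\sum_{j=1}^{k-1}\tau\|u_j\|_{1,p}.
$$
\end{lemma}

\begin{proof}
With $R:=(I+\tau A_{t_k})^{-1}$ we have
$$
u_k=\sum_{j=1}^k\tau R^{k-j+1}\big(\cR_j+(A_{t_k}-A_{t_j})u_j\big).
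$$
Since $\|(A_{t_k}-A_{t_j})u_j\|_{-1,p}\le Ct_{k-j}\|u_j\|_{1,p}$, Lemma \ref{lem:linear} (a) bounds the contribution of these terms by the second sum. Next let $\|\psi\|_{-1,p'}\le1$. By symmetry and Lemma \ref{lem:linear} (a),
$$
|\psi(R^l\cR_j)|=|\cR_j(R^l\psi)|\le Cb_j\big(t_l^{-\gamma}+\sqrt\tau\,t_l^{-1}\big)\le Cb_jt_l^{-\gamma}.
$$
Thus $\|R^l\cR_j\|_{1,p}\le Cb_jt_l^{-\gamma}$, which gives the first sum.
\end{proof}

\subsection{The Euler--Lagrange equation}
Let $\cS_\tau$ be the set of admissible functions $u$ with
$$
\|u\|_{C^1}\le\sqrt\tau,\qquad\|u\|_{2,p}\le1,\qquad\|u\|_{C^{2,\alpha}}\le\tau^{-1/8}.
$$
For $t\in[\tau,T]$ and $u^-,u\in\cS_\tau$ put
\begin{equation}\label{setting}
F:=E[t-\tau,u^-],\qquad g_i:=\frac{m_i}\tau\,\sd_{F_i},\qquad E^*:=E[t,u].
\end{equation}
Let $X^-:=\Psi_{t-\tau}+W_{t-\tau}u^-$ and $X:=\Psi_t+W_tu$ be the two parametrizations, and $\nu^-,\nu$ their unit normals. On $\Gamma_{ij}(E(0))$ set $g:=(g_i-g_j)\circ X$.

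If $\varphi$ is admissible, then so is $\hat\varphi:=\varphi/\Jac\Psi_t$. The first variation of $\cF(\cdot\,;F,\tau)$ at $E^*$ in the direction $W_t\hat\varphi$ is
\begin{equation}\label{variation}
\cN[t,u^-,u](\varphi):=\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\int_M\sigma\Jac(X+\varepsilon W_t\hat\varphi)+\int_M g\,(W_t\hat\varphi\cdot\nu)\Jac X .
\end{equation}

\begin{lemma}\label{lem:expansion}
Let $u^-,u\in\cS_\tau$ and $\|u-u^-\|_\infty\le\tau$. Then
$$
\cN[t,u^-,u]=\frac{u-u^-}\tau+A_tu-\cR[t,u^-,u],
$$
where $\cR(\varphi)=\int_M(f\varphi+G\cdot\nabla\varphi)$ satisfies
\begin{gather}
|\cR(\varphi)|\le C\big(\tau+\|u\|_{1,p}+\|u^-\|_{1,p}\big)\big([\varphi]+\sqrt\tau\|\varphi\|_{1,p'}\big),\label{res_weak}\\
\|f\|_p+\|G\|_{1,p}\le C\tau^{1/p},\qquad \|f\|_{C^\alpha}+\|G\|_{C^{1,\alpha}}\le C\tau^{-\alpha}.\label{res_strong}
\end{gather}
Moreover, if $\cN[t,u^-,u]=0$, then $E^*$ satisfies \eqref{herring} and
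\begin{equation}\label{EL}
\sigma_{ij}H_{ij}+g_i-g_j=0\quad\text{on }\Gamma_{ij}(E^*).
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: the area term.} In an orthonormal tangent frame $(e_l)$ of the smooth interface,
\begin{multline*}
\frac{\Jac(\Psi_t+w)}{\Jac\Psi_t}=1+\Div w\\
+\frac12\Big(\sum_l(\nu_t\cdot\nabla_lw)^2+(\Div w)^2-\sum_{l,l'}(e_l\cdot\nabla_{l'}w)(e_{l'}\cdot\nabla_lw)\Big)+O(|\nabla w|^3).
\end{multline*}
Take $w=W_tu$. Up to terms of order zero in $u$, the normal part of $\nabla w$ is $\nabla u$ and the tangential part has rank at most one. For a matrix of rank one the last two quadratic terms cancel. So the part quadratic in $\nabla u$ is $\frac12(du,du)_t$.

At $u=0$ the first variation of the area is $\int_M\sigma H_t\varphi$, because the boundary terms cancel by \eqref{herring}. Therefore the first term of \eqref{variation} equals
$$
\int_M\sigma H_t\varphi+a_t(u,\varphi)-\int_M(f_0\varphi+G\cdot\nabla\varphi),\qquad G=Bu+G_2 .
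$$
Here $B$ is a smooth coefficient, and $f_0,G_2$ are smooth functions of $(x,t,u,\nabla u)$ with
$$
|f_0|\le C(|u|+|\nabla u|),\qquad |G_2|\le C(|u|+|\nabla u|)^2.
$$

{\it Step 2: the distance term.} Put $\dot u:=(u-u^-)/\tau$ and $v:=(X-X^-)/\tau$. Then $|\dot u|\le1$ and
$$
v=\p_t\Psi_t+W_t\dot u+O(\tau+|u^-|),
$$
so $|v|\le C$. For $x\in\Gamma_{ij}(E(0))$, both $\sd_{F_i}$ and $\sd_{F_j}$ vanish at $X^-(x)$. Hence $|g|\le C$ on $M$. Also $g$ is $C/\tau$-Lipschitz.

Suppose that $x$ has distance at least $C_0\tau$ from $\p M$, with $C_0$ large. By \eqref{separation}, a point of the interfaces of $F$ nearest to $X(x)$ has the form $X^-(x')$, where $x'$ is an interior point of the same sheet within distance $C\tau$ of $x$. Thus
$$
\sd_{F_i}(X(x))=-\sd_{F_j}(X(x))=(X(x)-X^-(x'))\cdot\nu^-(x')=\tau\,v\cdot\nu^-(x)+O(\tau\,\omega(x)),
$$
where $\omega(x)$ is the oscillation of $\nu^-$ on the ball of radius $C\tau$ about $x$. By Morrey's inequality on these balls and Fubini's theorem, $\|\omega\|_p\le C\tau\|\nabla\nu^-\|_p\le C\tau$. So at such points
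$$
g=m(V_t+\dot u)+O(\tau+\omega+|u^-|+|\nabla u^-|).
$$
On all of $M$ we have
$$
(W_t\hat\varphi\cdot\nu)\Jac X=\varphi+O(|u|+|\nabla u|)\,\varphi .
$$
Since $mV_t+\sigma H_t=0$ by \eqref{mcf}, we obtain the stated form of $\cN$ with $f=f_1+f_2$, where
$$
\|f_1\|_p\le C(\tau+\|u\|_{1,p}+\|u^-\|_{1,p}),\qquad|f_2|\le C\,\mathbf 1_{\{r\le C_0\tau\}} .
$$

{\it Step 3: the estimates.} By \eqref{bracket}, $|\int f_2\varphi|\le C\tau[\varphi]$. An integration by parts and \eqref{bracket} give $|\int Bu\cdot\nabla\varphi|\le C\|u\|_{1,p}[\varphi]$. Finally $\|G_2\|_p\le C\sqrt\tau\|u\|_{1,p}$. This proves \eqref{res_weak}.

The first bound in \eqref{res_strong} follows from $\|f_2\|_p\le C\tau^{1/p}$ and $\|f_1\|_p+\|G\|_{1,p}\le C\sqrt\tau$. For the second, $g$ and $\dot u$ are bounded and $C/\tau$-Lipschitz, so their $C^\alpha$-norms are at most $C\tau^{-\alpha}$. Since $W^{2,p}\subset C^{1,2\alpha}$, interpolation gives $\|u\|_{C^{1,\alpha}}\le C\tau^{1/4}$. Hence $\|f\|_{C^\alpha}\le C\tau^{-\alpha}$ and
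$$
\|G\|_{C^{1,\alpha}}\le C\|u\|_{C^{1,\alpha}}(1+\|u\|_{C^{2,\alpha}})\le C.
$$

{\it Step 4: critical points.} Let $\cN=0$. The map $\hat\varphi\mapsto W_t\hat\varphi\cdot\nu$ is pointwise multiplication by a matrix close to the identity. Test functions vanishing near $\p M$ therefore give \eqref{EL}. The remaining boundary term shows that the $\sigma$-weighted sum of the three conormals of $E^*$ is orthogonal to the normal plane of $\cJ(E(t))$. This sum lies in the normal plane of $\cJ(E^*)$, and the two planes are close. So the sum vanishes, and rotating it by $\pi/2$ gives \eqref{herring}.
\end{proof}

\subsection{Critical partitions are minimizers}
In this subsection constants may also depend on $K$.

\begin{proposition}\label{prop:minimal}
Let $K>0$ and let $\tau$ be sufficiently small, depending on $K$. In the setting \eqref{setting}, suppose that $\|u\|_{1,p},\|u^-\|_{1,p}\le K\tau$ and that $E^*$ satisfies \eqref{herring} and \eqref{EL}. Then for every partition $E$
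$$
\cF(E;F,\tau)-\cF(E^*;F,\tau)\ge\frac c\tau\sum_{i=1}^N\int_{E_i}\dist(x,E_i^*)\,dx .
$$
In particular, $E^*$ is the unique minimizer of $\cF(\cdot\,;F,\tau)$.
\end{proposition}

\begin{proof}
We may assume that $\cF(E;F,\tau)<\infty$. Below, $\varrho,\delta_{ij},d_i$ refer to $E^*$. The partition $F$ is the image of $E^*$ under a homeomorphism which moves points by at most $C\tau$. Hence
\begin{equation}\label{sd_close}
|\sd_{F_i}-\sd_{E_i^*}|\le C\tau\quad\text{in }\R^n .
\end{equation}

Put $L:=\tau^{-1/8}$ and $\ell:=\tau^{1/4}$, so that $L\ell\to0$ as $\tau\to0$. Extend each $\Gamma_{ij}(E^*)$ slightly beyond its boundary by extending $X$. The extension is $C^1$-close to a smooth hypersurface, and its curvatures are at most $CL$. So its signed distance $s_{ij}=-s_{ji}$, chosen with $\nabla s_{ij}=\nu_{ij}$ on the interface, is of class $C^2$ in $\{\delta_{ij}<10\ell\}$, and $|\nabla^2s_{ij}|\le CL$ there. Fix a smooth $\eta:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$.
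\smallskip

{\it Step 1: the calibration near the junction.} Consider the tube $\{\varrho<2\ell\}$ around one component of $\cJ(E^*)$, and call its phases $1,2,3$. For $a\in\{12,23,31\}$ put $\zeta_a:=\sigma_a\nabla s_a$, and let $S:=\sum_a\zeta_a$. By \eqref{herring}, $|S|\le CL\varrho$; also $|\nabla S|\le CL$. Any two of the $\zeta_a$ are uniformly linearly independent.

We distribute the defect $S$ among the three fields. Fix $a$, and let $b,b'$ be the other two indices. Put $e^a_a:=0$, and determine $e^a_b\in\operatorname{span}\{\zeta_b,\zeta_{b'}\}$ and $e^a_{b'}:=S-e^a_b$ by
$$
e^a_b\cdot\zeta_b=e^a_{b'}\cdot\zeta_{b'}=\kappa|S|^2 .
$$
These vectors are bounded by $C(|S|+\kappa|S|^2)$, with $C$ independent of $\kappa$. If we fix $\kappa$ large and then take $\tau$ small, we get $|e^a_b|^2\le e^a_b\cdot\zeta_b$ for all $a,b$.

By \eqref{separation} there are functions $\vartheta_a\ge0$ with $\sum_a\vartheta_a=1$, $|\nabla\vartheta_a|\le C/\varrho$, and $\vartheta_a=1$ on $\{\delta_a\le c_0\varrho\}$. For instance, normalize the products $\prod_{b\ne a}(\delta_b-c_0\varrho)_+$. The fields $e_b:=\sum_a\vartheta_ae^a_b$ satisfy
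$$
\sum_be_b=S,\qquad |e_b|^2\le e_b\cdot\zeta_b,\qquad |e_b|\le CL\varrho,\qquad|\nabla e_b|\le CL,
$$
where the second property follows by convexity. Moreover $e_b=0$ on $\{\delta_b\le c_0\varrho\}$.

The three fields $\zeta_b-e_b$ sum to zero. So there is a linear map $\Xi^0(x):\R^{N-1}\to\R^n$ with
$$
\Xi^0(q_i-q_j)=\zeta_{ij}-e_{ij}\quad\text{for } ij\in\{12,23,31\},
$$
which vanishes on the orthogonal complement of the plane spanned by these differences. For a unit vector $\nu$,
\begin{equation}\label{coercive}
\sigma_b-(\zeta_b-e_b)\cdot\nu\ge\frac{\sigma_b}2|\nu-\nabla s_b|^2+\frac{|e_b|^2}{\sigma_b}-|e_b||\nu-\nabla s_b|\ge\frac{\sigma_b}4|\nu-\nabla s_b|^2 .
\end{equation}

On the junction, $\Xi^0$ is an isometry on that plane, because it preserves the three side lengths of the triangle $q_1q_2q_3$. By \eqref{simplex}, no other difference $q_i-q_j$ lies in the plane. Since $L\ell$ is small, throughout the tube
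\begin{equation}\label{absent}
|\Xi^0(q_i-q_j)|\le\sigma_{ij}-c\qquad\text{if }i\ne j\text{ and }\{i,j\}\not\subset\{1,2,3\}.
\end{equation}

{\it Step 2: the global calibration.} Let $\Xi^{ij}z:=\sigma_{ij}^{-1}\big(z\cdot(q_i-q_j)\big)\nabla s_{ij}$, a linear map of norm one. Set
$$
\Xi:=\eta\Big(\frac\varrho\ell\Big)\Xi^0+\Big(1-\eta\Big(\frac\varrho\ell\Big)\Big)\sum_{i<j}\eta\Big(\frac{2\delta_{ij}}{c_0\ell}\Big)\Xi^{ij},\qquad \xi_i:=\Xi q_i .
$$
By \eqref{separation}, at most one term of the sum is nonzero at each point where $\varrho\ge\ell$. Thus the fields $\xi_i$ are compactly supported and $C/\ell$-Lipschitz, they satisfy $|\xi_i-\xi_j|\le\sigma_{ij}$, and
$$
\xi_i-\xi_j=\sigma_{ij}\nabla s_{ij}\quad\text{in the wedge }\ U_{ij}:=\Big\{\delta_{ij}\le\frac{c_0}2\min\{\varrho,\ell\}\Big\}.
$$
Define the excess
$$
\Exc(E):=\sum_{i<j}\int_{\p^*E_i\cap\p^*E_j}\big(\sigma_{ij}-(\xi_i-\xi_j)\cdot\nu_{ij}\big)\,d\cH^{n-1}.
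$$
Its integrands are nonnegative, and $\Exc(E^*)=0$. By the divergence theorem, $\cP(E)=\Exc(E)+\sum_i\int_{E_i}\Div\xi_i$. Therefore
\begin{equation}\label{identity}
\cF(E;F,\tau)-\cF(E^*;F,\tau)=\Exc(E)+\sum_{i\ne j}\int_{E_i\cap E_j^*}h_{ij}\,dx,
\end{equation}
where $h_{ij}:=g_i-g_j+\Div(\xi_i-\xi_j)$.
\smallskip

{\it Step 3: a lower bound for $h_{ij}$.} Let $i\ne j$, $x\in E_j^*$ and $d:=d_i(x)$. By \eqref{sd_close},
\begin{equation}\label{crude}
h_{ij}(x)\ge \frac{m_id}\tau-\frac C\ell .
\end{equation}
Hence $h_{ij}(x)\ge cd/\tau$ if $d\ge d_0:=C_1\tau/\ell$, for a suitable $C_1$. Suppose that $d<d_0$, and put $C_2:=2/c_0^2$ and $\varrho_0:=C_2d_0$. Note that $\varrho_0$ has order $\tau^{3/4}$, so $\tau\ll\varrho_0\ll\sqrt\tau$.

If $x\notin U_{ij}$, the second inequality in \eqref{separation} gives $\varrho(x)\le C_2d\le\varrho_0$. In this case we keep \eqref{crude}.

If $x\in U_{ij}$, its nearest point $\bar x$ on the interfaces of $E^*$ lies in the interior of $\Gamma_{ij}(E^*)$, and $d=s_{ij}(x)$. We have $|\Delta s_{ij}(x)-H_{ij}(\bar x)|\le CL^2d$. So \eqref{EL} gives
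$$
h_{ij}(x)\ge(g_i-g_j)(x)-(g_i-g_j)(\bar x)-CL^2d\ge-\frac{Cd}\tau\ge-\frac C\ell\,\frac d{\varrho_0}.
$$
If in addition $\varrho(x)>\varrho_0$, more is true. By \eqref{separation}, near the segment $[\bar x,x]$ the function $\sd_{F_i}=-\sd_{F_j}$ is the signed distance from $\Gamma_{ij}(F)$. Its gradient is close to $\nu_{ij}(\bar x)$, since both interfaces are $C^1$-close to the smooth one. Hence $h_{ij}(x)\ge\frac{m_i+m_j}{2\tau}d-CL^2d\ge cd/\tau$.

Altogether,
\begin{equation}\label{h_bound}
h_{ij}\ge\frac c\tau\,d_i-\frac C\ell\,\omega_i\qquad\text{a.e. in }E_j^*.
\end{equation}
Here $\omega_i:=d_i/\varrho_0+\mathbf 1_{\{\varrho\le C_2d_i\}}$ in the tubes $\{\varrho\le\varrho_0\}$ around those components of the junction which bound $E_i^*$, and $\omega_i:=0$ elsewhere.
\smallskip

{\it Step 4: a trace inequality.} We claim that
\begin{equation}\label{trace}
\int_{E_i}\omega_i\,dx\le C\sqrt\tau\,\Exc(E)+\frac C{\sqrt\tau}\int_{E_i}d_i\,dx .
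\end{equation}

Fix a component of the junction with phases $i,j,k$, and put $s:=s_{ij}$, $s':=s_{ik}$. We work in its tube $\{\varrho<\ell\}$, where $\Xi=\Xi^0$. There are bounded $CL$-Lipschitz vector fields $Y,Y'$ in the span of $\nabla s,\nabla s'$ with
$$
Y\cdot\nabla s=0,\qquad Y\cdot\nabla s'=-1,\qquad Y'\cdot\nabla s=Y'\cdot\nabla s'=-1 .
$$
In the tube, $E_i^*=\{s<0,\ s'<0\}$ and $c\varrho\le|s|+|s'|\le2\varrho$. Moreover $\max\{s,s'\}\le d_i$. Following the flow of $Y'$, we also see that $d_i\le C_3\max\{s,s',0\}$ where $\varrho\le\varrho_0$. By symmetry it suffices to estimate the integral of $\omega_i$ over $E_i\cap\{s>0,\ s\ge s'\}$.

Let $\theta(z):=\min\{2,(1-z)_+\}$, so that $\theta'=-1$ on $(-1,1)$ and $\theta'=0$ outside $[-1,1]$. Define
$$
\beta:=s_+\,\eta\Big(\frac s{\sqrt\tau}\Big)\eta\Big(\frac{s'}{\sqrt\tau}\Big),\qquad
Z:=\beta\Big[\theta\Big(\frac{s'}{\varrho_0}\Big)+\theta\Big(\frac{s'}{C_2C_3s}\Big)\Big]Y+\frac{\beta^2}{\sqrt\tau}\,Y',
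$$
with $Z:=0$ where $s\le0$. This field is Lipschitz and compactly supported in the tube.

In $\Div Z$, the derivative of the bracket along $Y$ contributes the nonnegative term
$$
\beta\Big[\frac1{\varrho_0}\mathbf 1_{\{|s'|<\varrho_0\}}+\frac1{C_2C_3s}\mathbf 1_{\{|s'|<C_2C_3s\}}\Big].
$$
Since $Y\cdot\nabla s=0$, $L\le\tau^{-1/2}$ and $\beta\le2\sqrt\tau$, all other terms are bounded by $Cs_+/\sqrt\tau$. Hence, a.e. in the tube,
\begin{equation}\label{divZ}
\Div Z\ge c\,\omega_i\mathbf 1_{\{s>0,\ s\ge s'\}}-\frac C{\sqrt\tau}\,d_i .
\end{equation}

Now let $\nu$ be the outer normal at a point of $\p^*E_i$ in the tube, and put $\varepsilon:=\min\{|\nu-\nabla s|,|\nu-\nabla s'|\}$. Then
$$
Y\cdot\nu\le C\varepsilon,\qquad Y'\cdot\nu\le-1+C\varepsilon\le-\tfrac12+C\varepsilon^2 .
$$
Consequently
$$
Z\cdot\nu\le C\beta\varepsilon-\frac{\beta^2}{2\sqrt\tau}+C\sqrt\tau\,\varepsilon^2\le C\sqrt\tau\,\varepsilon^2 .
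$$
Almost every point of $\p^*E_i$ belongs to some $\p^*E_l$, $l\ne i$. There $\varepsilon^2$ is bounded by a constant times the integrand of $\Exc(E)$: use \eqref{coercive} if $l\in\{j,k\}$, and \eqref{absent} otherwise. Thus $\int_{E_i}\Div Z\le C\sqrt\tau\,\Exc(E)$. Combining this with \eqref{divZ} and summing over the finitely many components of the junction, we get \eqref{trace}.
\smallskip

{\it Step 5: conclusion.} Since $\sqrt\tau/\ell=\tau^{1/4}$, from \eqref{identity}, \eqref{h_bound} and \eqref{trace} we obtain
$$
\cF(E;F,\tau)-\cF(E^*;F,\tau)\ge(1-C\tau^{1/4})\Exc(E)+\frac{c-C\tau^{1/4}}\tau\sum_i\int_{E_i}d_i\,dx .
$$
For small $\tau$ this gives the stated inequality. If $E$ is a minimizer, then $E_i\subset E_i^*$ up to null sets for every $i$, and so $E=E^*$.
\end{proof}

\section{Proof of Theorem \ref{teo:main}}\label{sec:proof}

We construct $u_0=0$ and $u_k\in\cS_\tau$, for $\tau\le t_k\le T$, such that
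\begin{equation}\label{induction}
\|u_k\|_{1,p}\le K\tau,\qquad\|u_k-u_{k-1}\|_\infty\le\tau,\qquad\cN[t_k,u_{k-1},u_k]=0 .
\end{equation}
The constant $K$ is chosen in Step 2, and $\tau_0$ is chosen after $K$. Constants depending on $K$ are written $C_K$. Those in Lemmas \ref{lem:linear}--\ref{lem:expansion} do not depend on $K$.
\smallskip

{\it Step 1: a fixed point problem.} Suppose that $u_0,\dots,u_{k-1}$ have been constructed, and let
$$
\cK:=\{u\in\cS_\tau:\ \|u\|_{1,p}\le K\tau,\ \|u-u_{k-1}\|_\infty\le\tau\}.
$$
This set contains $u_{k-1}$, and it is convex and compact in $C^1(M)$. For $u\in\cK$ let $\tilde u\in\cV^p$ solve
\begin{equation}\label{fixed}
\frac{\tilde u-u_{k-1}}\tau+A_{t_k}\tilde u=\cR[t_k,u_{k-1},u].
\end{equation}
By Lemma \ref{lem:expansion}, a fixed point of $u\mapsto\tilde u$ satisfies \eqref{induction}. Formula \eqref{variation} shows that this map is continuous from the $C^1$ topology to $\cV^p$. If it sends $\cK$ into $\cK$, then by compactness it is continuous in $C^1$, and Schauder's fixed point theorem provides $u_k$. So it remains to prove that $\tilde u\in\cK$.
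\smallskip

{\it Step 2: the estimate in $W^{1,p}$.} Put $y_j:=\|u_j\|_{1,p}$ for $j<k$, and $y_k:=\|\tilde u\|_{1,p}$. For $1\le j\le k$ apply Lemma \ref{lem:stability} to the first $j$ terms of $u_1,\dots,u_{k-1},\tilde u$, using \eqref{res_weak}. In the last summand we bound the norm of the third argument of $\cR$ by $K\tau$. This gives
$$
y_j\le C\tau+CK\tau^{2-\gamma}+C\sum_{l=1}^{j-1}\tau\,t_{j-l}^{-\gamma}\,y_l .
$$
If $K\tau^{1-\gamma}\le1$, it follows that
$$
y_j\le C_*\tau+C_*\sum_{l=1}^{j-1}\tau\,t_{j-l}^{-\gamma}\,y_l,
$$
with $C_*$ independent of $K$. Since $\gamma<1$, we can choose $\lambda$ with $C_*\int_0^\infty s^{-\gamma}e^{-\lambda s}ds\le\frac12$. Induction on $j$ then gives $y_j\le2C_*e^{\lambda t_j}\tau$. We set $K:=2C_*e^{\lambda T}$, and obtain $\|\tilde u\|_{1,p}\le K\tau$.
\smallskip

{\it Step 3: the increment.} By \eqref{fixed} and \eqref{res_weak}, $\|\tilde u-u_{k-1}\|_{-1,p}\le C_K\tau^2$. Also $\|\tilde u-u_{k-1}\|_{1,p}\le2K\tau$. For small $\tau$, \eqref{interpolation} yields
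$$
\|\tilde u-u_{k-1}\|_p\le C_K\tau^{3/2},\qquad\|\tilde u-u_{k-1}\|_\infty\le C_K\tau^{11/8}\le\tau .
$$

{\it Step 4: higher norms.} The quotient $(\tilde u-u_{k-1})/\tau$ has $L^p$-norm at most $C_K\sqrt\tau$ by Step 3, and $C^\alpha$-norm at most $C_K$ by Morrey's inequality. We move it to the right side of \eqref{fixed} and apply Lemma \ref{lem:linear} (b) with \eqref{res_strong}. For small $\tau$,
$$
\|\tilde u\|_{2,p}\le C_K\tau^{1/p}\le1,\qquad\|\tilde u\|_{C^{2,\alpha}}\le C_K\tau^{-1/10}\le\tau^{-1/8}.
$$
Finally, by \eqref{interpolation}, $\|\tilde u\|_{C^1}\le C(K\tau)^{3/4}\le\sqrt\tau$. Thus $\tilde u\in\cK$. None of the smallness conditions on $\tau$ depends on $k$, so the construction reaches time $T$.
\smallskip

{\it Step 5: identification of the flat flow.} By Lemma \ref{lem:expansion} and Proposition \ref{prop:minimal}, $E[t_k,u_k]$ satisfies \eqref{herring} and is the only minimizer of $\cF(\cdot\,;E[t_{k-1},u_{k-1}],\tau)$. Since $E[0,u_0]=E(0)$, induction on $k$ shows that the flat flow is unique and that
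$$
E(\tau,k)=E[t_k,u_k].
$$
This proves (a).

The homeomorphism carrying $E(t_k)$ to $E[t_k,u_k]$ moves points by at most $C\|u_k\|_\infty\le C\tau$. This gives the bounds on the Hausdorff distances and on the volumes. Comparing Jacobians gives
$$
|\cP(E[t_k,u_k])-\cP(E(t_k))|\le C\|u_k\|_{1,p}\le C\tau,
$$
which completes (b).

Finally, for $t\le T$ we have $|E_i(t)\Delta E_i(\tau\lfloor t/\tau\rfloor)|\le C\tau$. Hence $E(\tau,\lfloor t/\tau\rfloor)\to E(t)$ in $L^1$ as $\tau\to0^+$. Since $T<T^\dag$ is arbitrary, every GMM agrees with the smooth flow on $[0,T^\dag)$. \qed

\begin{remark}\label{rem:sharp}
(a) \emph{The rate is optimal.} Let $N=2$, let $E_1(0)$ be a ball of radius $r_0$, and put $\kappa:=(n-1)\sigma_{12}/(m_1+m_2)$. The smooth flow has radius $r(t)=(r_0^2-2\kappa t)^{1/2}$. By uniqueness, the discrete sets are concentric balls. By \eqref{EL} their radii satisfy $r_{k-1}=r_k+\kappa\tau/r_k$. Hence
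$$
r(t_k)^2-r_k^2=\kappa^2\tau^2\sum_{j=1}^kr_j^{-2}\ge \kappa^2r_0^{-2}\,t_k\,\tau .
$$

(b) \emph{Assumption \eqref{simplex} cannot be replaced by the strict triangle inequalities.} Let $n=2$, $N=4$, $\sigma_{12}=\sigma_{23}=\sigma_{13}=1$, and $\sigma_{i4}=s\in(1/2,1/\sqrt3)$ for $i\le3$. At a junction of the phases $1,2,3$ with equal angles, insert a triangle of phase $4$ whose vertices lie on the three curves at distance $\rho$ from the junction. This changes $\cP$ by $3(\sqrt3s-1)\rho+o(\rho)$, and the distance term by $O(\rho^2/\tau)$. For small $\rho$ the total change is negative. So no minimizer contains such a junction, and Theorem \ref{teo:main} (a) fails for every flow that has one.
\end{remark}

\end{document}
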